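\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Fibrations without local sections]{Stable rationality of fibrations without local sections}
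\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec.intro}
The subject of this paper is the failure of stable rationality for complex
varieties fibered over a rational base, with fibrations in del Pezzo surfaces
of degree $6$ as the guiding example.
The specialization method \cite{voisin}, \cite{CTP} has established this failure
for very general members of many classes: conic bundles \cite{HKT},
quadric bundles \cite{HPT}, \cite{Sduke}, Brauer--Severi surface bundles
\cite{KTsb}, and del Pezzo fibrations of low degree \cite{ABP}, \cite{KO}, \cite{li}.
Fibrations also underlie the results on hypersurfaces in
\cite{Sslopes}, \cite{Storsion}, \cite{hotchkiss}, \cite{BBPZ}.
Each class has required its own argument, because the obstruction,
an unramified cohomology class or a differential form,
comes from particular features of the fibers.

Kresch and Tschinkel \cite{KT} constructed models of sextic del Pezzo surface
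bundles (DP6 bundles) with such applications in mind.
The generic fiber of a DP6 bundle is determined by covers of the base of
degrees $2$ and $3$ and a Brauer class on each \cite{blunk}.
Cubic fourfolds of discriminant $18$ are examples \cite{AHTV}.
To our knowledge, stable rationality has remained open for very general DP6 bundles with
minimal generic fiber.

Here we prove a theorem that makes no assumption on the type of the fibers.
It says that a local obstruction to the existence of a section is enough to
make all sufficiently twisted, very general fibrations stably irrational.

\begin{defi}
A \emph{fibration} is a morphism $X\to S$ of smooth projective varieties
over an algebraically closed field of characteristic zero, with
geometrically connected generic fiber.
The \emph{index} $\ind(Y)$ of a variety $Y$ over a field is the greatest common
divisor of the degrees of its closed points.
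The \emph{torsion order} $\Tor(X)$ is the least positive integer that annihilates
the Chow group of zero-cycles of degree $0$ on $X$ over every field extension;
it is $0$ if there is none.
\end{defi}

A stably rational variety is retract rational, and a retract rational variety
has torsion order $1$. The torsion order divides the degree of every
unirational parametrization; see \cite{CL}.

For positive real numbers $w_1,\dots,w_j$, linearly independent over $\Q$,
we denote by $\C_w$ the completion of $\C(s_1,\dots,s_j)$ for the valuation
that is trivial on $\C$ and takes the value $w_i$ on $s_i$.

\begin{defi}
\label{def.obstructed}
A \emph{family} is a smooth projective morphism $\cY\to U$ with connected fibers,
where $U\subset\PP^n_\C$ is open and dense. It is
\begin{itemize}
\item \emph{obstructed in dimension $m$} if the fiber over some point of $U(E((t)))$
has index greater than $1$, for a finitely generated extension $E/\C$ of
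transcendence degree less than $m$;
\item \emph{$N$-obstructed in dimension $m$} if the fiber over some point of $U(\C_w)$
has index divisible by $N$, for some $w=(w_1,\dots,w_j)$ with $j\le m$.
\end{itemize}
\end{defi}

Let $X$ be a smooth projective model of the base change of a family by a very
general rational map $S\dashrightarrow\PP^n$ of large degree,
where $S$ is any rational variety of dimension $m$.
Our main result (Theorem \ref{thm.main}) is:
\begin{itemize}
\item if the family is obstructed in dimension $m$, then $X$ is not retract rational;
\item if it is $N$-obstructed in dimension $m$, then $N$ divides $\Tor(X)$.
\end{itemize}
For instance, every action of a finite abelian $p$-group without fixed points,
on any smooth projective variety, gives rise to stably irrational fibrations
(Corollary \ref{cor.kummer}).

For DP6 bundles we obtain the following.
\begin{itemize}
\item Over any rational surface, a very general DP6 bundle of large degree has
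torsion order exactly $6$ (Theorem \ref{thm.six}).
\item Suppose that the double cover attached to a DP6 bundle over $\PP^2$ is branched
along a very general curve of degree at least $10$, and that its Brauer class is
unramified and nonzero. Then the total space is not stably rational, whatever the class
and the remaining data may be. There is a parallel statement for the triple cover
(Theorem \ref{thm.covers}).
\item These fourfolds form smooth families in which rational members are dense
(Corollary \ref{cor.dense}).
\end{itemize}

\begin{rema}
Fibers of different stable birational types can be played against each other by
means of the motivic volume \cite{shinder}, \cite{NO}.
Theorem \ref{thm.main} also covers the critical situation in which all fibers over fields of
transcendence degree less than $\dim S$ are rational, as happens for DP6 bundles over a surface.
The degree bound in Theorem \ref{thm.main} is not explicit, and we obtain nothing for
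cubic fourfolds; see Remark \ref{rem.range}.
\end{rema}

The proofs rest on a non-archimedean counterpart to the fact that a real variety
with disconnected real locus is not stably rational.
Over a field of Puiseux series, monomial valuations of the function field of the
base are parametrized by $\R^m$. Suppose that the generic fiber has a point at one of them,
and that this one is enclosed by valuations at which the index is divisible by $N$.
A tropical volume form, cut off along the enclosure, is then an invariant of
zero-cycles modulo $N$. No cohomology class is required to vanish on the fibers, and
no singular model has to be analyzed.

Several ingredients have precedents.
Superposing a split and a nonsplit model, each dominant in its own region, goes back to
\cite{AM}, \cite{CTO}, and is explicit in Schreieder's work \cite{Sslopes}.
Our invariant is a version with finite coefficients of the tropical classes
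of Milnor symbols \cite{liu}, \cite{mikami}.
Non-uniruled divisors serve to isolate part of a degeneration, much as stably irrational strata do in \cite{NO}.
The real surfaces in Section \ref{sect.dp6} are built in the manner of Viro's patchworking.

Section \ref{sect.index} collects facts about indices over valued fields.
Section \ref{sect.obstruction} establishes the obstruction (Theorem \ref{thm.criterion}),
and Section \ref{sect.basechange} deduces Theorem \ref{thm.main}.
DP6 bundles are treated in Section \ref{sect.dp6}.

\section{Indices over valued fields}
\label{sect.index}
A \emph{valued field} is a field $H\supset\C$ with a real valuation $v$, trivial on $\C$.
Its valuation ring is $\cO_H$ and its value group is $\Gamma_H$.
The value of a vector is the minimum of the values of its entries.
Since the residue characteristic is zero, the degree of a finite extension of complete
valued fields is the product of the ramification index and the residue degree.

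Let $\cY\to U$ be a family. We write $Y_a$ for the fiber over the point with
homogeneous coordinates $a$. Let $D$ be a nonconstant form with $\{D\ne0\}\subset U$.

\begin{lemm}
\label{lem.newton}
There is a constant $C_D\ge1$ with the following property.
Let $H$ be a complete valued field, and let $a$, $a'\in\cO_H^{n+1}$ satisfy
$D(a)\neq 0$ and $v(a-a')>C_D\,v(D(a))$.
Then $Y_a$ has an $H$-point if and only if $Y_{a'}$ does, and $\ind(Y_a)=\ind(Y_{a'})$.
\end{lemm}

\begin{proof}
Pull the family back to $\{D\ne0\}\subset\A^{n+1}$ and take its closure in the product of
$\A^{n+1}$ with a projective space.
A point $x\in Y_a(H)$ is integral in one of the standard affine charts.
Let $I$ be the ideal of the closure in this chart and $c$ its codimension.
Consider the products $h\Delta$, where $\Delta$ is a maximal minor of the Jacobian matrix of some
$f_1,\dots,f_c\in I$ with respect to the fiber coordinates, and $hI\subset(f_1,\dots,f_c)$.
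By smoothness and the Nullstellensatz, these products generate, modulo $I$,
an ideal containing a power $D^i$. We take one $i\ge1$ for all charts, and put $C_D=2i$.

One of the products has value at most $i\,v(D(a))$ at $(a,x)$.
Hensel's lemma gives $x'$ with $f_1(a',x')=\dots=f_c(a',x')=0$ and $v(x-x')>i\,v(D(a))$.
Then $h(a',x')\ne0$, so $x'\in Y_{a'}(H)$.
The hypothesis is symmetric in $a$ and $a'$, and it persists over finite extensions of $H$.
\end{proof}

\begin{lemm}
\label{lem.descent}
Let $H_0\subset H$ be complete valued fields with $\Q\subset\Gamma_{H_0}$.
Suppose that the residue degree $f$ is finite, and that $\Gamma_H/\Gamma_{H_0}$ is finitely
generated, with torsion subgroup of order $e$.
If a variety $Y$ over $H_0$ has an $H$-point, then $\ind(Y)$ divides $ef$.
\end{lemm}

\begin{proof}
Let $H_1$ be the algebraic closure of $H_0$ in $H$.
By Hensel's lemma $H_1$ and $H$ have the same residue field.
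If $h\in H^\times$ and $i\,v(h)\in\Gamma_{H_1}$ with $i\geq1$, then $h^i$ is the product of an element of $H_1$
and a unit congruent to $1$. That unit is an $i$th power, so $v(h)\in\Gamma_{H_1}$.
Hence $[H_1:H_0]=ef$, and $\Gamma_H$ is the direct sum of $\Gamma_{H_1}$ and a free group of finite rank.
Replacing the generators of the latter by nearby rational numbers, we see that
$\Gamma_{H_1}$ is existentially closed in $\Gamma_H$ as an ordered group.
A henselian field of residue characteristic zero is existentially closed in an
extension whenever its value group and its residue field are \cite{KP}.
Thus $Y(H_1)\ne\emptyset$.
\end{proof}

The next two lemmas propagate the conditions of Definition \ref{def.obstructed}.

\begin{lemm}
\label{lem.divisor}
Let $Y$ be a smooth projective variety over $E((t))$ whose index is divisible by a prime $p$.
Let $E'$ be an extension, of degree prime to $p$, of a purely transcendental extension of $E$.
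Let $H_0\supset E'((t))$ be a complete valued field, inducing a $t$-adic valuation,
with residue field $E'$ and value group $\Q\oplus\Z v(t)$.
Then $p$ divides $\ind(Y_{H_0})$.
\end{lemm}

\begin{proof}
Choose a regular projective model over $E[[t]]$ whose special fiber $\sum a_iD_i$ has simple
normal crossings. A closed point of degree $d$ on $D_i$, lying on no other component,
lifts to a closed point of degree $a_id$ on $Y$.
The index of the smooth variety $D_i$ can be computed on any dense open subset \cite{GLL},
so $p$ divides $a_i\ind(D_i)$.
Extending $E$ to $E'$ does not change the $p$-part of $\ind(D_i)$.

Let $H/H_0$ be finite, of residue degree prime to $p$, and let $x\in Y(H)$.
Every $D_i$ containing the specialization of $x$ has index prime to $p$, so $p\mid a_i$.
Hence $v(t)\in p\Gamma_H$, and $p$ divides the ramification index.
\end{proof}

\begin{lemm}
\label{lem.cone}
Let $Y$ be a smooth projective variety over $\C(s_1,\dots,s_j)$ whose index over $\C_w$ is divisible by $N$.
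There is an open convex cone $\sigma\subset\R_{>0}^j$, containing $w$, such that
\[ v(s_1)\wedge\dots\wedge v(s_j)\in N\,{\textstyle\bigwedge^j}\,\Gamma_H \]
for every valued field $H\supset\C(s_1,\dots,s_j)$ with $Y(H)\ne\emptyset$ and $(v(s_1),\dots,v(s_j))\in\sigma$.
\end{lemm}

\begin{proof}
Choose a smooth model of $Y$, proper over $\A^j$, on which $s_1\cdots s_j=0$ is supported on a
simple normal crossing divisor $\bigcup D_i$.
Let $a_i\in\Z^j$ be the vector of orders of $s_1,\dots,s_j$ along $D_i$.
For $I$ with $\bigcap_{i\in I}D_i\ne\emptyset$, let $\sigma_I$ be the cone spanned by the $a_i$, $i\in I$.
As $w$ lies on no rational hyperplane, we may choose $\sigma$ so that it meets $\sigma_I$ only when
$w$ is an interior point of $\sigma_I$ in $\R^j$.

A point of $Y(H)$ extends to $\cO_H$. Let $I$ index the components through its specialization.
Then $(v(s_1),\dots,v(s_j))=\sum_{i\in I}\gamma_ia_i$ with positive $\gamma_i\in\Gamma_H$.
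So $w$ is interior to $\sigma_I$, and $\Lambda=\sum_{i\in I}\Z a_i$ has finite index $g$ in $\Z^j$.
All maximal minors of $(a_i)_{i\in I}$ are divisible by $g$, hence so is the wedge product.
It remains to show that $N\mid g$.

Fix a prime $p$. Among the linear sections $\rho$ of $(a_i)\colon\R^I\to\R^j$,
those with $\rho(\Lambda)\subset\Z_{(p)}^I$ are dense.
Choose one with $\rho(w)\in\R_{>0}^I$, and choose $\Lambda'\subset\Lambda$ of index prime to $p$ with
$\rho(\Lambda')\subset\Z^I$.
Let $H'$ be the completion, for the monomial valuation $w$, of the function field of the torus with
cocharacter lattice $\Lambda'$. The components of $\rho$ are characters $\chi_i$ of positive value.

At a general closed point of $\bigcap_{i\in I}D_i$ take local coordinates that include equations of the $D_i$.
Substitute $\chi_i$ for these equations and $0$ for the other coordinates.
This gives an $H'$-point of the model at which each $s_l$ is the $l$th coordinate character, multiplied by
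a power series in the $\chi_i$ with nonzero constant term.
The resulting embedding $\C_w\subset H'$ has degree $[\Z^j:\Lambda']$: by successive approximation,
characters representing the cosets of the value group form a basis.
Since $Y(H')\ne\emptyset$, the integer $N$ divides $g\,[\Lambda:\Lambda']$.
As $p$ was arbitrary, $N\mid g$.
\end{proof}

\section{The obstruction}
\label{sect.obstruction}
Let $k$ be the algebraic closure of $\C(\tau)$ in the field of Puiseux series,
with $v(\tau)=1$, and let $K=k(x_1,\dots,x_m)$.
We fix functions $t_1,\dots,t_r$ and an open set $\mathcal R\subset\R^r$ in one of two ways.
\begin{itemize}
\item {\it Toric case:} $r=m$, $t_i=x_i$, and $\mathcal R=\R^m$.
\item {\it Divisorial case:} $r=1$, $\mathcal R=\R_{>0}$, and $t_1\in\C[x_1,\dots,x_m]$ is an irreducible
polynomial whose zero locus $Z$ is not uniruled.
\end{itemize}

We call $u\in\mathcal R$ \emph{generic} if $1,u_1,\dots,u_r$ are linearly independent over $\Q$.
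Then $v$ has a unique extension $v_u$ to $K$ with $v_u(t_i)=u_i$ which, in the divisorial case,
restricts to $u\cdot\ord_Z$ on $\C(x_1,\dots,x_m)$.
The completion $K_u$ has value group $\Q\oplus\Z u_1\oplus\dots\oplus\Z u_r$.
Its residue field $\kappa$ is $\C$, respectively $\C(Z)$.
For $h\in K^\times$, the function $u\mapsto v_u(h)$ is piecewise affine with finitely many pieces,
so it is bounded on bounded sets.

\begin{theo}
\label{thm.criterion}
Let $X\to\PP^m_k$ be a fibration with generic fiber $Y$.
Let $\Pi\subset\mathcal R$ be a product of compact intervals, and $u^0$ a generic point of its interior.
Suppose that $N$ divides $\ind(Y_{K_u})$ for all generic $u$ in a neighborhood of $\partial\Pi$.
\begin{itemize}
\item In the toric case, $N$ divides $\ind(Y_{K_{u^0}})\cdot\Tor(X)$.
\item In the divisorial case, if $N>1$ and $Y(K_{u^0})\ne\emptyset$, then $X$ is not retract rational.
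\end{itemize}
\end{theo}

\begin{proof}
Put $F=K_{u^0}$. Let $\overline F$ be the completion of its algebraic closure, with value group
$\Gamma=\Gamma_F\otimes\Q$. Let $x^0\in\A^m(F)$ be the point given by $K\subset F$.
The classes of $u^0_1,\dots,u^0_r$ form a basis of $\Gamma/\Q$, and we compute determinants in this basis.
Moving the faces of $\Pi$ slightly, we may suppose that the $2r$ endpoints of its intervals are
linearly independent in the $\Q$-vector space $\R/\Gamma$.

\medskip
\emph{The invariant.}
Let $X_F=X\times_kF$. Put $\theta=(v(t_1),\dots,v(t_r))$.
Let $\Omega$ be the set of points of the Berkovich space of $X_{\overline F}$, lying over $\A^m$, at which
$\theta\in\Pi$ and, in the divisorial case, also
\[ \psi:=\min_i v(x_i-x_i^0)>0. \]
For $x\in X(\overline F)$ define
\[
\omega(x)=\begin{cases}\det(\theta_1(x),\dots,\theta_r(x))&\text{if }x\in\Omega,\\ 0&\text{otherwise.}\end{cases}
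\]
Summing over geometric points extends $\omega$ to zero-cycles on $X_F$.
The values are integers, since the degree of a closed point is divisible by its ramification index.

Let $C$ be a smooth projective connected curve over $F$ with a morphism to $X_F$, and $h\in F(C)^\times$.
In the divisorial case we require $C=\PP^1_F$. We claim that
\begin{equation}
\label{eqn.reciprocity}
\sum_{x\in C(\overline F)}\ord_x(h)\,\omega(x)\equiv0\pmod N.
\end{equation}

This implies the theorem. Indeed, $\omega$ vanishes on $X(k)$, and it equals the degree on zero-cycles
supported on the fiber $Y_F$ over $x^0$.
In the toric case, $\omega$ modulo $N$ is defined on the Chow group, and it takes the value
$\ind(Y_F)$ on a class of degree $0$.
In the divisorial case, $\omega$ modulo $N$ is constant on $R$-equivalence classes of $X(F)$ and takes the
values $0$ and $1$. A smooth projective retract rational variety has only one class over every field \cite[\S8]{KS}.

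\medskip
\emph{A flow on the skeleton.}
To prove \eqref{eqn.reciprocity}, we may suppose that the $x_i$ are defined and the $t_i$ are nonzero at the
generic point of $C$; otherwise $C$ does not meet $\Omega$.
Choose a skeleton $G$ of $C_{\overline F}$ with infinite legs toward the zeros and poles of $h$, of the $t_i$,
and of those $x_i-x_i^0$ that are not identically zero.
For each of these functions the slope formula \cite[Thm.\ 5.15]{BPR} states the following.
\begin{itemize}
\item Its valuation factors through the retraction to $G$, and is affine with integer slope on each edge.
\item At a point of type $2$, the outgoing slopes are the orders of vanishing of its reduction, after scaling.
In particular they add up to $0$.
\item The slope on the leg toward $x$ is the order of the function at $x$.
\end{itemize}
Vertices of $G$ are of type $2$, as are retractions of points outside $G$. At such points all values lie in $\Gamma$.

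Put $\theta_0=v(h)$. For an oriented edge $\epsilon$ issuing from a vertex $\xi$, on which
$\theta_0,\dots,\theta_r$ have slopes $a_0,\dots,a_r$, let $J(\epsilon)$ be the determinant of the vectors
\[ (a_i,\theta_i(\xi))\in\Q\oplus\Gamma/\Q,\qquad i=0,\dots,r. \]
Moving along $\epsilon$ changes $(\theta_i)$ by a multiple of $(a_i)$, so reversing a bounded edge changes
only the sign of $J$.
The sum of $J$ over the edges issuing from a vertex is $0$.
The leg toward $x$ eventually lies in $\Omega$ exactly when $x\in\Omega$.
In that case $a_1=\dots=a_r=0$, so $J=\ord_x(h)\,\omega(x)$.

Next, $G\cap\Omega$ is open and closed in $G\cap\theta^{-1}(\Pi)$.
Only closedness in the divisorial case needs an argument.
Suppose that $\psi(\xi)=0$ at a limit $\xi$ of points of $G\cap\Omega$.
Then $\xi$ is of type $2$, and its residue curve is $\PP^1_{\bar\kappa}$.
Since $v(t_1)>0$, the reductions of the $x_i$ define a rational map $\PP^1_{\bar\kappa}\dashrightarrow Z_{\bar\kappa}$.
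At the point corresponding to a direction in which $\psi>0$, its value is the reduction of $x^0$,
which is the generic point of $Z$. The map is not constant, because $\psi(\xi)=0$.
This is impossible, as $Z$ is not uniruled.

We call a point of $\Omega$ on $C_{\overline F}$ an \emph{exit} if $\theta\in\partial\Pi$ there.
By the choice of $\Pi$, an exit lies in the interior of an edge of $G$, along which $\theta$ crosses a single face of $\Pi$.
We orient this edge away from $\Omega$.
Summing the relations at the vertices in $\Omega$ gives
\begin{equation}
\label{eqn.flow}
\sum_x\ord_x(h)\,\omega(x)+\sum_{\text{exits}}J=0.
\end{equation}

\medskip
\emph{Contribution of the exits.}
Let $\xi$ be an exit, at signed distance $\lambda$ from a vertex of its edge.
Then $\lambda\notin\Gamma$, and the completed residue field $\cH(\xi)$ has value group $\Gamma\oplus\Z\lambda$.
The number $J$ is the determinant of $\theta_0(\xi),\dots,\theta_r(\xi)$, modulo $\Q$, in the basis
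$\lambda,u_1^0,\dots,u_r^0$.
Thus $J$ depends only on these values, the value group, and the face that is crossed.
The Galois conjugates of $\xi$ are therefore exits with the same $J$.
Let $c$ be their number. By \eqref{eqn.flow}, it suffices to show that $cJ\in N\Z$, and we may suppose $J\ne0$.

Let $H$ be the completed residue field at the image of $\xi$ in the Berkovich space of $C$,
and let $f$ be its residue degree over $F$.
Let $\theta_i$ be the coordinate that is constant on the face, and $F_1$ the closure of $F(t_i)$ in $H$.
Then $F_1$ has residue field $\kappa$ and value group $\Gamma_F\oplus\Z\theta_i(\xi)$, and
$\overline F_1=F_1\widehat\otimes_F\overline F$ is a field.
The algebra $H\otimes_{F_1}\overline F_1$ is the product of the fields $\cH$ at the $c$ conjugates,
each of degree $|a_i|$. So $[H:F_1]=c|a_i|$.
Let $\mu$ be the covolume of the lattice $\Gamma_H/\Q$ in our basis.
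The covolume of $\Gamma_{F_1}/\Q$ is $|a_i|$, so also $[H:F_1]=f|a_i|/\mu$. Therefore $c=f/\mu$, and
\begin{equation}
\label{eqn.exit}
c\,|J|=f\cdot\bigl[\Gamma_H:\Q+\Z\theta_0(\xi)+\dots+\Z\theta_r(\xi)\bigr].
\end{equation}

Since $J\ne0$, the point $u=\theta(\xi)\in\partial\Pi$ is generic.
Hence $\xi$ lies over the generic point of $\PP^m_k$ and induces $v_u$ on $K$; in the divisorial case this
uses $\psi(\xi)>0$. So $K_u\subset H$, with residue degree $f$, and $Y(H)\ne\emptyset$.
The torsion subgroup of $\Gamma_H/\Gamma_{K_u}$ embeds in the finite group whose order is the index in \eqref{eqn.exit}.
By Lemma \ref{lem.descent}, $\ind(Y_{K_u})$ divides $cJ$. This proves \eqref{eqn.reciprocity}.
\end{proof}

\section{Base change}
\label{sect.basechange}
Let $\cY\to U\subset\PP^n$ be a family, $S$ a smooth projective rational variety of dimension $m$,
and $\cL$ an ample line bundle on $S$.
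A general element $\varphi$ of
\[ V_e=H^0(S,\cL^{\otimes e})^{n+1} \]
defines a rational map $S\dashrightarrow U$.
We denote by $X_\varphi$ a smooth projective model of the base change of $\cY$.

\begin{theo}
\label{thm.main}
For all sufficiently large $e$ and very general $\varphi\in V_e$:
\begin{itemize}
\item[(i)] if the family is obstructed in dimension $m$, then $X_\varphi$ is not retract rational;
\item[(ii)] if the family is $N$-obstructed in dimension $m$, then $N$ divides $\Tor(X_\varphi)$.
\end{itemize}
In particular, $X_\varphi$ is not stably rational in case \emph{(i)}, nor in case \emph{(ii)} when $N>1$.
\end{theo}

\begin{proof}
We identify $k(S)$ with $K$, and choose the form $D$ of Lemma \ref{lem.newton} not to vanish at the
point given by Definition \ref{def.obstructed}.
We first construct $a\in K^{n+1}$ with $D(a)\ne0$ such that
\begin{equation}
\label{eqn.everywhere}
v_u(a)\ge0\quad\text{and}\quad N\mid\ind\bigl((Y_a)_{K_u}\bigr)\qquad\text{for all generic }u\in\mathcal R.
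\end{equation}
We also specify a point $o\in\mathcal R$ and functions $y_1,\dots,y_r$ with $v_u(y_i)=|u_i-o_i|$.

\medskip
\emph{Case} (i). Let $N=p$ be a prime dividing the index over $E((t))$.
Adjoin variables to $E$ to reach transcendence degree $m-1$.
If $m>1$, pass to a cyclic cover of a smooth projective model, of prime degree different from $p$,
branched along a sufficiently ample smooth divisor.
We obtain the function field $E'$ of a non-uniruled hypersurface $Z=\{t_1=0\}\subset\A^m$,
and we work in the divisorial case.

Identify the completion of $\C(x_1,\dots,x_m)$ along $Z$ with $E'((t))$, where $t=t_1$.
This field embeds in every $K_u$. By Lemma \ref{lem.divisor}, homogeneous coordinates in $E[[t]]$ of the given point
satisfy \eqref{eqn.everywhere}. By Lemma \ref{lem.newton}, so does a sufficiently close
approximation $a$ with entries in the local ring of $Z$; the required closeness does not depend on $u$.
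Put $o=2$ and $y_1=\tau^2t_1/(\tau^4+t_1^2)$.

\medskip
\emph{Case} (ii). We work in the toric case, with $o=0$ and $y_i=x_i/(1+x_i^2)$.
By Lemma \ref{lem.newton}, we may suppose that the given point has coordinates in $\C[s_1,\dots,s_j]$.
The cone $\sigma$ of Lemma \ref{lem.cone} is open, so it contains a basis $b_1,\dots,b_j$ of $\Z^j$.
We obtain $a$ by substituting
\[ s_i=\prod_{l=1}^j y_l^{\,b_{l,i}}. \]
For generic $u$, the vector of values of the $s_i$ is $\sum_l|u_l|b_l\in\sigma$,
and its entries form a basis of $\Z u_1+\dots+\Z u_j$.
If $Y_a$ has a point over a finite extension $H$ of $K_u$, then Lemma \ref{lem.cone} shows that
$u_1\wedge\dots\wedge u_m$ is divisible by $N$ in $\bigwedge^m(\Gamma_H/\Q)$.
So $N$ divides the ramification index, and \eqref{eqn.everywhere} holds.

\medskip
We now treat both cases together. Choose $c\in\C^{n+1}$ with $D(c)\ne0$, and put
\[ b=\tau^{-1}(y_1\cdots y_r)^\nu,\qquad\varphi_1=a+bc. \]
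Then $v_u(b)=\nu\sum_i|u_i-o_i|-1$. Let
\[ \Pi=\{\|u-o\|_\infty\le1\},\qquad\cN=\{1/2\le\|u-o\|_\infty\le3/2\}. \]
For large $\nu$ we have $v_u(b)>C_D\,v_u(D(a))$ on $\cN$.
By Lemma \ref{lem.newton}, the index of $Y_{\varphi_1}$ over $K_u$ is divisible by $N$ for all generic $u\in\cN$.
For generic $u^0$ close to $o$ we have $v_{u^0}(b)<0$, so that $v_{u^0}(b^{-1}\varphi_1-c)>0$.
Since $Y_c(\C)\ne\emptyset$ and $v(D(c))=0$, the same lemma gives a $K_{u^0}$-point on $Y_{\varphi_1}$.

For all large $e$ there is a nonzero $h\in H^0(S_k,\cL^{\otimes e})$ with $h\varphi_1\in V_e\otimes k$.
The quotients by $h$ of a basis of sections have bounded values on $\cN\cup\{u^0\}$.
So the preceding inequalities hold with $\varphi/h$ in place of $\varphi_1$, for all $\varphi$ in a
$\tau$-adic neighborhood of $h\varphi_1$ in $V_e\otimes k$.
For these $\varphi$, Theorem \ref{thm.criterion} gives the conclusion of (i), respectively (ii), over $k$.

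Finally, let $k_0\subset\C$ be a countable algebraically closed field of definition for $\cY\to U$, $S$, and $\cL$.
Balls in $k$ are uncountable, so the neighborhood contains a point $\varphi$ whose coordinates are
algebraically independent over $k_0$.
A very general $\varphi'\in V_e$ has the same property.
The fields $k$ and $\C$ are algebraically closed of the same uncountable cardinality, so some $k_0$-isomorphism
$k\cong\C$ takes $\varphi$ to $\varphi'$. It preserves torsion order and retract rationality.
\end{proof}

\begin{coro}
\label{cor.kummer}
Let $A=(\mu_l)^m$ act on a smooth projective variety $Y$, and let $N$ be the greatest common divisor
of the lengths of the orbits.
Let $\widetilde S\to\PP^m$ be the $A$-cover obtained by extracting $l$th roots of $f_1/f_0,\dots,f_m/f_0$,
where $f_0,\dots,f_m$ are very general forms of the same, sufficiently large, degree.
Then $N$ divides the torsion order of any smooth projective model of $(\widetilde S\times Y)/A$.
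\end{coro}

\begin{proof}
Consider the family $(\mathbb G_m^m\times Y)/A\to\mathbb G_m^m/A\subset\PP^m$ and its tautological point over $\C_w$.
Suppose that the fiber has a point over a finite extension $H$.
The image in $A$ of the absolute Galois group of $H$ has index dividing $[H:\C_w]$, and it fixes the
specialization of the point in $Y(\C)$. So $N$ divides $[H:\C_w]$, and Theorem \ref{thm.main}(ii) applies.
\end{proof}

\begin{rema}
Let $p$ be a prime and $2\le s<p^m$. Let $(\mu_p)^m$ act on the coordinates of $\PP^s$ by distinct characters.
The Fermat hypersurface of degree $p$ has no fixed point, so the family of smooth
hypersurfaces of degree $p$ is $p$-obstructed in dimension $m$.
Hence a very general hypersurface of bidegree $(e,p)$ in $\PP^m\times\PP^s$ has torsion order
divisible by $p$ for large $e$.
This is the entire range in which the Tsen--Lang theorem does not provide a section.
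By comparison, the Fermat--Pfister forms of \cite{Storsion} have $2^m$ variables.
\end{rema}

\section{Sextic del Pezzo surface bundles}
\label{sect.dp6}
A sextic del Pezzo surface $Y$ over a field $K$ determines \'etale algebras $L$ and $M$ of degrees $2$ and $3$,
and classes $\eta\in\Br(L)[3]$ and $\zeta\in\Br(M)[2]$.
Both classes are split by $L\otimes_KM$ and have trivial corestriction to $K$, and all such data occur \cite{blunk}.
The following are equivalent \cite[\S3]{AHTV}: $Y$ is rational; $Y(K)\ne\emptyset$; both classes vanish.
Consequently:
\begin{itemize}
\item if $\eta\ne0$ then $3\mid\ind(Y)$, and if $\eta=0$ then $\ind(Y)\mid2$;
\item if $\zeta\ne0$ then $2\mid\ind(Y)$, and if $\zeta=0$ then $\ind(Y)\mid3$.
\end{itemize}
The vertices of the hexagon of exceptional curves show that $\ind(Y)\mid6$ in all cases.

Our questions are birational, so a DP6 bundle will mean any fibration whose generic fiber is a sextic del Pezzo surface.
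This includes resolutions of the models in \cite{KT}.

\begin{lemm}
\label{lem.upper}
If $X\to S$ is a DP6 bundle with generic fiber $Y$, and $S$ is rational, then $\Tor(X)$ divides $\ind(Y)$.
\end{lemm}

\begin{proof}
Let $z$ be a zero-cycle of degree $\ind(Y)$ on $Y$; its closure is a correspondence from $S$ to $X$.
Let $F$ be the function field of $X$ and $\delta\in X(F)$ the generic point.
As $Y_F$ is rational, $\ind(Y)\delta$ is rationally equivalent to $z_F$.
The latter is the image under the correspondence of an $F$-point of $S$, and that point is equivalent to a constant one.
So $\ind(Y)\delta$ is equivalent to a constant cycle, which suffices \cite{CL}.
\end{proof}

There is a family containing all DP6 bundles over surfaces.
Let $\mathsf G$ be the group of type $\mathsf G_2$, with maximal torus $T$.
Its normalizer lies in $\mathrm{SL}_3\rtimes\mathfrak S_2$ and is isomorphic to
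$T\rtimes(\mathfrak S_2\times\mathfrak S_3)=\Aut(Y_0)$, where $Y_0$ is the split sextic del Pezzo surface.
Let $U\subset\PP(\mathfrak g_2)=\PP^{13}$ be the regular semisimple locus.
Taking centralizers gives a morphism $U\to\mathsf G/\Aut(Y_0)$, and we let $\cY\to U$ be the pullback of
$(\mathsf G\times Y_0)/\Aut(Y_0)$.

Let $K\supset\C$ be a field over which all octonion algebras split, so that $H^1(K,\mathsf G)$ is trivial.
Every torsor under $\Aut(Y_0)$ then comes from a maximal torus of $\mathsf G_K$,
whose Lie algebra contains regular elements.
So every sextic del Pezzo surface over $K$ is a fiber of $\cY$.
This applies to function fields of surfaces, and to $\C_w$ in two variables.

\begin{theo}
\label{thm.six}
For this family, any smooth projective rational surface $S$, all large $e$, and very general $\varphi\in V_e$,
the fourfold $X_\varphi$ has torsion order $6$.
\end{theo}

\begin{proof}
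A diagonal matrix of order $3$ with distinct eigenvalues and a cyclic permutation generate a group $(\Z/3\Z)^2$
that acts on $\PP^2$ without fixed points. The action lifts to $Y_0$.
The automorphisms $(x,y)\mapsto(-x,y)$ and $(x,y)\mapsto(x^{-1},y^{-1})$ of $Y_0$ generate a group $(\Z/2\Z)^2$.
It has no fixed point, as one sees from the conic bundle $x\colon Y_0\to\PP^1$.
As in the proof of Corollary \ref{cor.kummer}, the corresponding twists over $\C_w$ have index divisible by $3$,
respectively $2$. We conclude by Theorem \ref{thm.main}(ii) and Lemma \ref{lem.upper}.
\end{proof}

We turn to bundles with a prescribed cover. Let $(q,\ell)$ be $(2,3)$ or $(3,2)$.
Let $V$ be the affine space of polynomials
\[ P=z^q+a_1(x,y)z^{q-1}+\dots+a_q(x,y),\qquad\deg a_i\le id, \]
where we suppose that
\begin{equation}
\label{eqn.range}
d\ge5\ \text{ if }q=2,\qquad d\ge3\ \text{ if }q=3.
\end{equation}
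For general $P$, the closure $W_P\subset\PP(1,1,1,d)$ of $P=0$ is a smooth cover of $\PP^2$ of degree $q$.
When $q=2$ it is a general double plane with branch curve of degree $2d$.

Let $\Lambda\subset H_2(W_P,\Z)=H^2(W_P,\Z)$ be the orthogonal complement of the pullback of a line.
That class has square $q$, which is prime to $\ell$.
By the Kummer sequence, $\Br(W_P)[\ell]$ is therefore a quotient of $\Lambda/\ell\Lambda$.

\begin{lemm}
\label{lem.monodromy}
Let $\Sigma$, $T\in\Lambda$ satisfy $\Sigma\cdot T=\pm1$ and $T^2=0$.
Every nonzero class in $\Lambda/\ell\Lambda$ is carried by monodromy to $\Sigma+iT$, for some $i\in\Z$.
\end{lemm}

\begin{proof}
The affine part of $W_P$ is diffeomorphic to the Milnor fiber of $z^q+x^{qd}+y^{qd}$, and its complement is a smooth connected curve.
So $W_P$ is simply connected, and $\Lambda$ is the Milnor lattice $\Lambda_0$ modulo its radical.
It is even, with discriminant group $\Z/q\Z$, and both its indices of inertia are at least $3$.
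Hence it contains two orthogonal hyperbolic planes \cite[Cor.\ 1.13.5]{nikulin}.

The singularity can be morsified within $V$, by adding linear terms, so its monodromy group acts on $\Lambda$
through the monodromy of $V$.
For an isolated hypersurface singularity in $\C^3$ that is not hyperbolic, this group consists of all
isometries of $\Lambda_0$ of real spinor norm $1$ that act trivially on the cokernel of
$\Lambda_0\to\Lambda_0^\vee$ \cite{ebeling}.
In particular, all Eichler transvections of $\Lambda$ are realized.
By Eichler's criterion \cite[Prop.\ 3.3]{GHS}, monodromy is then transitive on the vectors $\alpha$
of given square with $\alpha\cdot\Lambda=\Z$.

Lift the given class to $\alpha\in\Lambda$ so that the greatest common divisor of its two coordinates in a hyperbolic plane
is a power of $\ell$. The form is nondegenerate modulo $\ell$, so $\alpha\cdot\Lambda=\Z$.
The same holds for every $\Sigma+iT$, and $(\Sigma+iT)^2=\Sigma^2\pm2i$ takes all even values.
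\end{proof}

Now let $P\in V(k)$ have coefficients in $\R[\tau,\tau^{-1}]$, with $W_P$ smooth, and let $K=k(x,y)$.
We work in the toric case of Section \ref{sect.obstruction}.
Elements of $k$ converge for small real $\tau>0$.
This identifies $H^2(W_P,\Z/\ell\Z)$ with the cohomology of the complex surfaces $W_\tau$, for small $\tau>0$.
For $u\in\R^2$ we write $\tau^u=(\tau^{u_1},\tau^{u_2})$, and
\[ T_u=\{|x|=\tau^{u_1},\ |y|=\tau^{u_2}\}\subset\C^2. \]

\begin{lemm}
\label{lem.compare}
Let $u$ be generic and $\tau$ sufficiently small, depending on $u$.
The preimage of $T_u$ in $W_\tau$ is a disjoint union of tori $T_H$, one for each factor $H$ of $k(W_P)\otimes_KK_u$,
with $T_H$ of degree $[H:K_u]$ over $T_u$.
A class $\gamma\in H^2(W_P,\Z/\ell\Z)$ has trivial image in $\Br(H)$ if and only if $\gamma\cdot T_H=0$.
\end{lemm}

\begin{proof}
For some root $\tau'$ of $\tau$, the class $\gamma$ is defined on the family of surfaces over a punctured \'etale
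neighborhood of $\tau'=0$. The values of $\tau'$, $x$, $y$ are linearly independent over $\Q$.
Given finitely many Laurent monomials of positive value, there is thus a basis $s_1,s_2,s_3$ of the group of
monomials, with $v_u(s_i)>0$, in which they have nonnegative exponents.
We arrange this for $\tau'$ and for the ratios of the other terms of the discriminant of $P$ to its leading term.

Let $\cO$ be the henselization of $\C[s_1,s_2,s_3]$ at the origin.
Over $\Spec(\cO[1/s_1s_2s_3])$ the cover $P=0$ is finite \'etale, and $\gamma$ is defined on it.
This scheme has the same finite covers as a small punctured polydisc $(\Delta^*)^3$.
For each cover, \'etale and singular cohomology with finite coefficients both agree with the cohomology of the fundamental group.
For small $\tau$ the torus $T_u$ lies in the polydisc, and $\pi_1(T_u)$ is the kernel of the homomorphism
$\Z^3\to\Z$ induced by $\tau'$.
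The algebraic closure of $K_u$ is generated by roots of $x$ and $y$, so its Galois group maps
isomorphically onto the profinite completion of the same kernel. Both assertions follow.
\end{proof}

\begin{prop}
\label{prop.real}
Let $\cN=\{3/2\le\|u\|_\infty\le3\}$.
There are $P$ as above, with coefficients algebraically independent over $\Q$, a class $\Sigma\in\Lambda$,
and a generic $u^0$ close to $0$, such that:
\begin{itemize}
\item for every generic $u\in\cN$, some torus $T_H$ over $T_u$ has $\Sigma\cdot T_H=\pm1$;
\item every torus $T_H$ over $T_{u^0}$ has $\Sigma\cdot T_H=0$.
\end{itemize}
\end{prop}

\begin{proof}
We define $P_0\in V(k)$ and, for small $\tau>0$, a subset $B\subset\R_{>0}^2\times\R$.
\begin{itemize}
\item {\it Double cover:} $P_0=z^2-f$ and $B=\{z^2\le f\}$, where
\[ f=x^2y^2(1+x^4+y^4-\tau^{-1}xy)-\tau^{50}(1+x^{10}+y^{10}). \]
\item {\it Triple cover:} $P_0=z(z-f)(z-g)$ and $B=\{0\le z\le\min(f,g)\}$, where
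\[ f=1+x^3+y^3-\tau^{-1}xy,\qquad g=xy-\tau^{50}(1+x^3+y^3). \]
\end{itemize}
The degrees are permitted by \eqref{eqn.range}.
The terms with $\tau^{50}$ make $B$ compact, with coordinates bounded by a power of $\tau^{-1}$.
The polynomial $P_0$ vanishes on $\partial B$.

For $\|u\|_\infty\le3$, a term with $\tau^{50}$ is never the term of least value.
The term with $\tau^{-1}$ has least value in $f$ exactly on a triangle containing $0$ in its interior.
Its vertices are $(1,0)$, $(0,1)$, and $(-\frac12,-\frac12)$, respectively $(-1,-1)$.
So for generic $u^0$ near $0$ and small $\tau$, the set $B$ has no point over $\tau^{u^0}$.

For generic $u\in\cN$, the leading coefficients of $f$ and $g$ are positive.
For the double cover the leading monomial of $f$ is moreover a square.
Hence $P_0$ has $q$ distinct roots in $K_u$, and the fiber of $B$ over $\tau^u$ is an interval.
The values of the differences of the roots are bounded uniformly on $\cN$.
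At the midpoint of the interval, $(-1)^qP_0$ is negative, with order in $\tau$ bounded uniformly on $\cN$.

Put
\[ P=P_0+(-1)^q\tau^\nu+\tau^{\nu'}Q,\qquad\nu'\gg\nu\gg0, \]
where $z^q+Q\in V(\R)$ has algebraically independent coefficients.
Then $P$ has algebraically independent coefficients, so $W_P$ is smooth.
By Hensel's lemma, $P$ splits over $K_u$ for all generic $u\in\cN$.
For small $\tau$, the function $(-1)^qP$ is positive on $\partial B$.
For generic $u\in\cN$ and $\tau$ small depending on $u$, it is negative at the midpoint above.

It follows that $\Sigma=B\cap\{P=0\}$ is a union of components of the real locus of $W_\tau$.
It is a compact smooth surface in $\R^3$, hence orientable.
Everything is semialgebraic in $\tau$, so for small $\tau$ we obtain a constant homology class.
It lies in $\Lambda$, because $\Sigma$ is contained in the affine part.
The surface $\Sigma$ meets the preimage of $T_u$ only over $\tau^u$, and does so transversally.
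Over $\tau^{u^0}$ it has no point.
For generic $u\in\cN$ it has a point over $\tau^u$, while each $T_H$ has exactly one point there.
\end{proof}

\begin{theo}
\label{thm.covers}
Assume \eqref{eqn.range}, and let $P\in V(\C)$ be very general.
Let $X\to\PP^2$ be a DP6 bundle whose \'etale algebra of degree $q$ is the function field of $W_P$.
Suppose that the corresponding Brauer class ($\eta$ if $q=2$, and $\zeta$ if $q=3$) is a nonzero element of $\Br(W_P)$.
Then $\ell$ divides $\Tor(X)$, and $X$ is not stably rational.
If the other Brauer class vanishes, then $\Tor(X)=\ell$.
\end{theo}

\begin{proof}
Choose an isomorphism $\C\cong k$ that takes $P$ to the polynomial of Proposition \ref{prop.real},
and regard $X$ as a variety over $k$. Lift the Brauer class to a nonzero $\gamma\in\Lambda/\ell\Lambda$.
The automorphisms of $k$ fixing $\overline\Q$ and the coefficients of $P$ act on $\Lambda/\ell\Lambda$
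through the full monodromy group.
Let $T$ be one of the tori with $\Sigma\cdot T=\pm1$.
Any two of the tori $T_H$, for equal or different $u$, have intersection number $0$,
since they can be made disjoint. By Lemma \ref{lem.monodromy} we may therefore alter the isomorphism so that
$\gamma=\Sigma+iT$, and then $\gamma\cdot T_H=\Sigma\cdot T_H$ modulo $\ell$ for all $T_H$.

By Lemma \ref{lem.compare}, the Brauer class remains nonzero after base change to $K_u$ for all generic $u\in\cN$,
and it vanishes after base change to $K_{u^0}$.
So the index of the generic fiber is divisible by $\ell$ in the first case, and divides $q$ in the second.
Theorem \ref{thm.criterion}, with $\Pi=[-2,2]^2$, gives $\ell\mid q\Tor(X)$.
The last assertion follows from Lemma \ref{lem.upper}.
\end{proof}

\begin{coro}
\label{cor.dense}
For each $(q,d)$ satisfying \eqref{eqn.range}, there is a smooth projective family of DP6 bundles over $\PP^2$,
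parametrized by a connected variety \'etale over $V$, whose very general member has torsion order $\ell$ and whose
rational members are dense in the Euclidean topology.
\end{coro}

\begin{proof}
Over the geometric generic point of $V$, choose $\gamma\in\Lambda/\ell\Lambda$ with nonzero image $\beta$ in $\Br(W_P)$.
This is possible since $p_g(W_P)>0$.
The corestriction of $\beta$ lies in $\Br(\PP^2)=0$, and $\beta$ has index $\ell$ \cite{dJ}.
If $q=2$, the division algebra has a unitary involution \cite[Thm.\ 3.1]{KMRT}, and a nonscalar symmetric
element generates a cubic extension $M$ such that $L\otimes M$ splits $\beta$.
If $q=3$, the quaternion algebra is split by a quadratic extension $L$ of the function field of $\PP^2$
\cite[Prop.\ 43.9]{KMRT}.
Taking the other Brauer class to be zero, we obtain a DP6 bundle. We spread it out, with its Brauer data,
over a connected variety \'etale over $V$.
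Theorem \ref{thm.covers} applies to the very general member.
A member is rational whenever $\gamma$ is the reduction of an integral class of type $(1,1)$.

As in \cite{AHTV} and \cite{HPT}, we use Green's criterion \cite[\S5.3.4]{voisinbook}.
Suppose that at one point of $V$ there is a primitive class $\lambda$ of type $(1,1)$ whose derivative maps the tangent
space of $V$ onto $H^{0,2}$. Then, for any small open set of parameters, the classes in $\Lambda\otimes\R$ that
are of type $(1,1)$ somewhere in that set contain an open cone.
Such a cone meets every coset of $\ell\Lambda$ in $\Lambda$, which gives the density.

We verify the hypothesis at the Fermat surface. Its Jacobian ring is
\[ R=\bigoplus_{i=0}^{q-2}z^iR',\qquad R'=\C[x_0,x_1,x_2]/(x_0^{qd-1},x_1^{qd-1},x_2^{qd-1}), \]
with $\deg z=d$. Put $s=2qd-d-3$. Then $H^{1,1}_{\mathrm{prim}}=R_s$ and $H^{0,2}=R_{s+qd}$,
the tangent space maps onto $R_{qd}$, and the derivative is multiplication \cite{steenbrink}, \cite[Ch.\ 6]{voisinbook}.
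Take $\lambda=(x_0+x_1+x_2)^s$.
By the hard Lefschetz theorem for $(\PP^{qd-2})^3$, multiplication by $\lambda$ maps $R'_j$ onto $R'_{j+s}$ when
$2j+s\ge3qd-6$. This holds for $j=(q-i)d\ge2d$, since $q\le3$.
\end{proof}

\begin{rema}
\label{rem.range}
Outside the range \eqref{eqn.range}, the group $\Br(W_P)$ vanishes unless $(q,d)$ is $(2,3)$, $(2,4)$, or $(3,2)$.
The first case includes the very general cubic fourfolds of discriminant $18$ \cite{AHTV}.
For these $\eta\ne0$, but the torsion order divides $2$, so the conclusion of Theorem \ref{thm.covers} does not hold.
We leave the other two cases open.
\end{rema}

\end{document}
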